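# Quasi-isometric rigidity of Aut(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 3$, every quasi-isometry of $\mathrm{Aut}(F_n)$ is at uniformly bounded distance from a left multiplication. Consequently, every finitely generated group quasi-isometric to $\mathrm{Aut}(F_n)$ maps to it with finite kernel and finite-index image.

## 1. Introduction

Throughout, $F$ is free of rank $n\ge3$, and $\Gamma=\mathrm{Aut}(F)$ carries a left-invariant word metric. An *$L$-embedding* is a map $f$ with
$$L^{-1}d(x,y)-L\le d(fx,fy)\le L\,d(x,y)+L .$$
It is an *$L$-quasi-isometry* if its image is also $L$-dense.

**Theorem A.** *For every $L$ there is $C$ such that every $L$-quasi-isometry of $\Gamma$ is within distance $C$ of left multiplication by a unique element of $\Gamma$.*

The main step also holds for maps that are not coarsely onto.

**Theorem B.** *For every $L$ there is $C$ such that every $L$-embedding $\Gamma\to\Gamma$ sends each coset of $\mathrm{Inn}(F)$ into the $C$-neighbourhood of a coset of $\mathrm{Inn}(F)$.*

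**Corollary C.**

1. *The natural map $\Gamma\to\mathrm{QI}(\Gamma)$ is an isomorphism.*
2. *Every finitely generated group quasi-isometric to $\Gamma$ has a homomorphism to $\Gamma$ with finite kernel and finite-index image.*
3. *If $\Gamma$ acts properly and cocompactly on a connected locally finite graph $X$, then $\mathrm{Aut}(X)$ is the semidirect product of a compact normal subgroup and $\Gamma$.*

### Previous results

The strongest rigidity theorem I know for $\mathrm{Aut}(F_n)$ is that of Bridson and Wade [BW], which builds on Bestvina and Bridson [BB]: for $n\geq3$ the group is its own abstract commensurator. Theorem A extends this from isomorphisms between finite-index subgroups to arbitrary quasi-isometries. The hypothesis $n\ge3$ is necessary, since $\mathrm{Aut}(F_2)$ has index five in its commensurator [BW].

For $\mathrm{Out}(F_n)$, rigidity of the spine [BV], commensurator rigidity [FH, HW] and measure equivalence rigidity [GH] are known. Guerch proved analogues of the first two for universal Coxeter groups [G1, G2].

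Quasi-isometric rigidity of mapping class groups is due to Mosher and Whyte for once-punctured surfaces [Mo], and to Hamenstädt [Ham] and Behrstock–Kleiner–Minsky–Mosher [BKMM] in general. Mosher raised the problem for $\mathrm{Aut}(F_n)$ in 2003, and explained that the Mosher–Whyte method does not apply because a free group has no fundamental class [Mo]. To my knowledge the problem has remained open for every $n\ge3$. The corresponding problem for $\mathrm{Out}(F_n)$ is not settled here.

### Method

Our last step resembles the scheme of Guerch [G1], which goes back to [BV]: recognise a class of free splittings intrinsically, show that fixing one star forces the neighbouring stars to be fixed, and propagate. Section 7 applies a similar argument, in a Cayley tree, to homeomorphisms of $\partial F$. Theorem B is what makes a quasi-isometry act on $\partial F$.

To prove Theorem B, we view $\Gamma$ as a bundle of trees over the spine of Outer space. The image of a top-dimensional flat contains fibre rays (§2), and a standard flat branches along many families of walls (§3). After passing to a limit, each family crossed by a fibre ray produces a noncyclic fixed subgroup, so at most $2n-2$ families are crossed (§§4–5). A fibre ray in a wrong direction would lead to one crossing $4n-7$ families (§6).

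The use of top-dimensional cycles is due to Whyte and Kleiner (see [Mo, BKS]). For branching flats compare [BBP]. The retractions below are modelled on those of Mitra [Mi] and Handel–Mosher [HM]. The products of free groups in §3 are those used in [BW].

### Conventions and quoted results

Put $N=2n-3$, and identify $g\in F$ with $\mathrm{ad}_g\colon x\mapsto gxg^{-1}$. A set lies *near* another if it lies in a bounded neighbourhood of it. We write $X\approx Y$ for finite Hausdorff distance. *Uniform* bounds depend only on $n$ and $L$.

We use the basic properties of von Neumann dimension [Lü, Ch. 1] and the following results.

* **(Q1)** Call automorphisms *similar* if they are conjugate by an inner automorphism. Over the similarity classes in one outer class, $\sum\max(0,\operatorname{rk}\mathrm{Fix}\,\theta-1)\le n-1$ ([BeH]; see also [GJLL, Theorem 1′]).
* **(Q2)** If $b\in\ell^2F$ is supported on words of length $r$, then convolution by $b$ has norm at most $(r+1)\|b\|_2$ [Haa].
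* **(Q3)** Let $r\geq 1$ and $1\ne g\in F$. If $c_1,\dots,c_{r-1}\in F$ do not commute with $g$ and $c_0,c_r\in F$ are arbitrary, then $c_0g^{m_1}c_1\cdots g^{m_r}c_r\ne1$ whenever all $|m_i|$ are large [Ba].
* **(Q4)** $\mathrm{Aut}(F_2)$ is a CAT(0) group [PRW], so centralisers of its elements are undistorted [BrH, III.Γ.4].
* **(Q5)** In a finitely generated group, the intersection of the $r$-neighbourhoods of finitely many subgroups lies near their intersection [MSW].

## 2. The tree bundle and its top-dimensional cycles

Consider minimal free simplicial $F$-trees with all valences at least $3$, up to equivariant isomorphism, ordered by collapse. The boundary of each is identified with $\partial F$. The order complex $K$ is the spine of Outer space. It is contractible of dimension $N$, and $\mathrm{Out}(F)$ acts on it properly and cocompactly [CV].

For a simplex $\sigma$ of $K$, let $T_\sigma$ be its largest tree. Let $E$ be the iterated mapping cylinder of the collapse maps. Its cells are $\sigma\times c$, where $c$ is a vertex or an edge of $T_\sigma$. It has dimension $N+1$, and it is contractible because $K$ and the trees are. The group $\Gamma$ acts on $E$ properly and cocompactly. The fibre over a vertex $T$ of $K$ is the $F$-tree $T$.

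We give the vertex sets of $K$ and $E$ their graph metrics, and write $d_T$ for the metric of a fibre. We write $[\xi,\eta]_T$ for the line in $T$ joining $\xi,\eta\in\partial F$, and $[x,\xi)$ for the ray to $\xi$ in the fibre of $x$.

* **(E1)** The projection $E\to K$ is $1$-Lipschitz, and paths in $K$ lift from any starting point. For $x,y\in T$, the distance $d_T(x,y)$ is bounded in terms of $d(x,y)$.
* **(E2)** Fibrewise projection onto the lines $[\xi,\eta]_T$ is $1$-Lipschitz. For distinct $\xi,\eta,\zeta$, the *median section* $T\mapsto\mathrm{med}_T(\xi,\eta,\zeta)$ is an isometric embedding. The lines $[\xi,\eta]_T$ and $[\xi,\eta]_{T'}$ are within Hausdorff distance $d(T,T')$. The rays $[x,\xi)$ and $[y,\xi)$ are within Hausdorff distance $d(x,y)$.
* **(E3)** Suppose $x$ is within $r$ of three lines $[\xi,\eta]$, $[\eta,\zeta]$, $[\zeta,\xi]$, taken in any fibres. Then its distance to the median in its own fibre is bounded in terms of $r$.

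The bound in (E1) follows from cocompactness. (E2) holds because collapse maps preserve lines, rays and medians. (E3) follows from the first two.

Let $T_0$ be the Cayley tree of a fixed basis, with identity vertex $o$. Given $f\colon\Gamma\to\Gamma$, we also write $f(x)$ for the point $f(x)o\in E$, and we put
$$q(x)=q_f(x)=f(x)T_0\in K .$$

### Cycles

Chains are possibly infinite cellular chains over $\mathbb F_2$, regarded as sets of cells. For an $N$-cycle $z$ of $K$, put $|z|=\{T_\sigma:\sigma\in z\}$. An $(N+1)$-chain $w$ of $E$ consists of a set $w_\sigma$ of edges of $T_\sigma$ for each $N$-simplex $\sigma$. Its support $|w|$ is the set of endpoints of these edges.

A $1$-cycle in a tree is the same thing as a finitely additive $\mathbb F_2$-valued measure of total mass zero on the clopen subsets of $\partial F$: an edge belongs to the cycle when its half-trees have mass $1$. Collapse maps preserve this measure. Thus $w$ is a cycle exactly when each $w_\sigma$ is a cycle and $\sigma\mapsto w_\sigma(U)$ is an $N$-cycle for every clopen $U$.

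So top-dimensional cycles of $E$ are measures of total mass zero with values in the $N$-cycles of $K$. We write $z\otimes\xi$ for the mass $z$ placed at $\xi$. For example, $z\otimes(\xi+\eta)$ consists of the lines $[\xi,\eta]_{T_\sigma}$ with $\sigma\in z$.

We use two standard facts, proved by filling cell by cell [Mo, §2]. A proper coarsely Lipschitz map $f$ of vertices into a uniformly contractible complex extends to a chain map $f_\#$ that stays boundedly close to $f$. Two such chain maps at bounded distance are boundedly chain homotopic. In particular, they agree on cycles whose degree is the dimension of the target.

**Lemma 2.1.** *Let $Y$ be $E$ or $K$, let $k=\dim Y$, and let $f\colon\mathbb Z^k\to Y$ be an $L$-embedding. Then $w=f_\#[\mathbb R^k]$ is the only nonzero $k$-cycle supported near $f(\mathbb Z^k)$, and $|w|\approx f(\mathbb Z^k)$ uniformly.*

*Proof.* Let $g$ be a coarse inverse of $f$, defined on a neighbourhood of the image. Then $g_\#w=[\mathbb R^k]$. Hence $w\neq0$, and $g(|w|)$ is uniformly dense. If $w'$ is any $k$-cycle in such a neighbourhood, then $w'=f_\#g_\#w'$, and $g_\#w'$ is $0$ or $[\mathbb R^k]$. ∎

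A *flat* is a quasi-isometrically embedded copy $P\subset\Gamma$ of $\mathbb Z^{N+1}$. All flats we use have uniform constants. For an $L$-embedding $f\colon\Gamma\to\Gamma$, let $w_f(P)$ be the cycle given by Lemma 2.1.

Call $\xi\in\partial F$ an *end* of $P$ if a fibre ray to $\xi$ lies near $f(P)$. Let $S_f(P)$ be the set of ends. Pulling such a ray back gives a proper path with bounded steps in $P$, the *track* of $\xi$. The track is well defined up to $\approx$, and it determines $\xi$.

**Lemma 2.2.** *There is a uniform $M$ with $2\le\#S_f(P)\le M$. Moreover,*
$$w_f(P)=\sum_{\xi\in S_f(P)}z_\xi\otimes\xi$$
*for nonzero $N$-cycles $z_\xi$.*

*Proof.* Let $\xi_1,\dots,\xi_k$ be distinct ends. For large $r$, choose $x_i\in[o,\xi_i)$ with $d(o,x_i)=r$. Given $i\ne j$, fix $\eta\neq\xi_i,\xi_j$. Projection onto the lines $[\xi_i,\eta]$ fixes $x_i$ and sends $x_j$ to a point independent of $r$. By (E2), $d(x_i,x_j)\ge r-O(1)$. Pull these points back to $P$ and let $r\to\infty$. Euclidean packing then bounds $k$ uniformly.

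Put $w=w_f(P)$. Every edge of $w_\sigma$ lies on a line contained in $w_\sigma$, and the endpoints of that line are ends. So $w_\sigma$ is a measure supported on the finite set $S_f(P)$. This gives the formula.

If $z_\xi=0$, then $|w|$ is contained in lines joining the other ends. By (E1) and (E2), a ray to $\xi$ does not lie near these lines, contradicting $|w|\approx f(P)$. Finally, there are at least two ends because $w\neq0$ has total mass zero. ∎

In particular, for $\sigma\in z_\xi$, the set $w_\sigma$ contains a ray to $\xi$.

### Limits

The $L$-embeddings with $f(1)=1$ form a compact space under pointwise convergence. The group $\Gamma$ acts on it on the right by
$$f^u(x)=f(u)^{-1}f(ux).$$
For $G\le\Gamma$, a *$G$-limit* of $f$ is an element of the closure of $\{f^u:u\in G\}$. A $G$-limit of a $G$-limit is a $G$-limit. We normalise $f(1)=1$ when convenient.

If $f_k\to f$, then $w_{f_k}(P)\to w_f(P)$ cell by cell. Indeed, by Lemma 2.1 every accumulation point is a nonzero cycle supported near $f(P)$.

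Suppose each $f_k$ has $m$ ends on $P$. Along a subsequence the ends and their coefficients converge, say to $\xi_i$ and $z_i$. Then
$$w_f(P)=\sum_{i=1}^m z_i\otimes\xi_i. \tag{1}$$
So $f$ has at most $m$ ends on $P$. It has fewer if two of the $\xi_i$ coincide or some $z_i$ vanishes.

## 3. A flat and its books

Write the basis as $a,x_2,\dots,x_n$. Call the elements of $\mathcal L=\{x_2^{\pm1},\dots,x_n^{\pm1}\}$ *letters*, write $\bar x=x^{-1}$, and put $I=\mathcal L\cup\{0\}$. For $v\in\mathbb Z^I$ define
$$\theta_v(a)=a,\qquad \theta_v(x)=a^{v_x-v_0}\,x\,a^{v_0-v_{\bar x}}\quad(x\in\mathcal L).$$
These automorphisms form a group $A\cong\mathbb Z^I/\mathbb Z(1,\dots,1)\cong\mathbb Z^{N+1}$. For $J\subset I$, let $\theta_J$ correspond to the indicator function of $J$. Thus $\theta_{\{0\}}=\mathrm{ad}_a^{-1}$.

Call a two-element subset of $I$ *admissible* unless it has the form $\{x,\bar x\}$.

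**Lemma 3.1.** *For each admissible pair $\{i,j\}$ there is an undistorted subgroup $D\times W\le\Gamma$ such that $D$ is free on two elements $t,t'$, $A=\langle t\rangle\times W$, and $W=\ker(v_i-v_j)$.*

*Proof.* We may assume that $j=y$ is a letter. Put $B=\langle a,y\rangle$, $V=\langle a,yay^{-1}\rangle$ and $\tau=\theta_{\{\bar y\}}$. Thus $\tau(y)=ya^{-1}$ and $\mathrm{Fix}(\tau|_B)=V$.

For $u\in V$ and a letter $x\neq y,\bar y$, let $\lambda_x(u)$ send $x$ to $ux$ and fix the other basis elements. Put $\lambda_0(u)=\mathrm{ad}_u^{-1}$. The groups $\lambda_k(V)$, for $k\in I\setminus\{y,\bar y\}$, commute with one another and with $\tau$. Also $\lambda_k(a)=\theta_{\{k\}}$. We claim that
$$(m,(u_k))\longmapsto\phi=\tau^m\prod_k\lambda_k(u_k)$$
is an injective quasi-isometric embedding of $\mathbb Z\times V^{N}$.

Send a vertex $p\in T$ of $E$ to the minimal $B$-subtree of $T$, with base point the projection of $p$. Call this map $\rho_0$. Define $\rho_x$ in the same way, using the projection of $xa^\infty$ as base point. These constructions commute with collapses. They therefore give coarsely Lipschitz maps to the spine of the space of pointed minimal free $B$-trees, on which $\mathrm{Aut}(B)$ acts properly and cocompactly.

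If $o_B$ is the pointed Cayley tree of $B$, then
$$\rho_k(\phi o)=\mathrm{ad}_{u_k}^{-1}\tau^m\,o_B .$$
For $k=0$ this holds because $\phi|_B=\mathrm{ad}_{u_0}^{-1}\tau^m$. For $k=x$, the left side depends only on the outer class of $\phi$. The representative $\mathrm{ad}_{u_x^{-1}u_0}\phi$ preserves $xB$ and restricts to $\mathrm{ad}_{u_x}^{-1}\tau^m$ on $B$, which gives the formula.

The group $V\times\langle\tau\rangle$ has finite index in the centraliser of $\tau$ in $\mathrm{Aut}(B)$, as one sees by projecting to $\mathrm{GL}_2(\mathbb Z)$. By (Q4), $|m|$ and all $|u_k|$ are bounded linearly in $|\phi|$. The formula also shows injectivity. This proves the claim.

Now take $t=\lambda_i(a)$ and $t'=\lambda_i(yay^{-1})$. ∎

Fix one such subgroup for each admissible pair, and call it the *book* of that pair. Let $\chi\colon A\to\mathbb Z$ be the exponent of $t$, so that $\chi=\pm(v_i-v_j)$.

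For distinct $\alpha,\beta\in\partial D$, the set $P_{\alpha\beta}=[\alpha,\beta]\times W$ is a flat, and $A$ is one of these. Applying a single chain map to the whole book gives
$$w_f(P_{\alpha\beta})=w_f(P_{\alpha\gamma})+w_f(P_{\gamma\beta}). \tag{2}$$

**Definition.** A book is *upright* for $f$ if there are an $N$-cycle $z\ne0$ and an injection $h\colon\partial D\to\partial F$ such that
$$w_f(P_{\alpha\beta})=z\otimes(h\alpha+h\beta)\qquad\text{for all }\alpha\ne\beta .$$

A book that is upright for $f$ is upright for every $A$-limit of $f$. The condition is clearly $A$-invariant. To see that it is closed, take limits of $z$ and of each $h\alpha$ along an ultrafilter. The limiting cycles $w(P_{\alpha\beta})$ are nonzero, so the limit of $z$ is nonzero and the limit of $h$ is injective.

## 4. Making books upright

Fix a book, and put $w=w_f(A)$. Define $\chi$ on $|w|$ by assigning to each point a point of $A$ whose image is uniformly near it. This function is uniformly coarsely Lipschitz.

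For $c\in\mathbb Z$, let $P_c^\pm$ be the flat determined by the two points $t^{\pm\infty}$ and $t^c(t')^\infty$ of $\partial D$. Put $S_c=S_f(P_c^-)$.

**Lemma 4.1.** *There is a uniform $C$ with the following property. Let $J$ be a segment of $[\xi,\eta]_{T_\sigma}$ contained in $w_\sigma$. Suppose $\chi$ takes on $J$ a value at most $c-C$ and a value at least $c+C$. Then, for some $\zeta\in S_c\setminus\{\xi,\eta\}$, the point $\mathrm{med}_{T_\sigma}(\xi,\eta,\zeta)$ lies on $J$ and within $C$ of $f(t^cW)$.*

*Proof.* Put $w^\pm=w_f(P_c^\pm)$. By (2), each edge of $J$ lies in exactly one of $w^-_\sigma$ and $w^+_\sigma$. By Lemma 2.1, $\chi\le c+C_0$ on edges of the first kind and $\chi\ge c-C_0$ on edges of the second, with $C_0$ uniform.

If $C>C_0$, both kinds occur. So some vertex $p$ of $J$ lies between edges of different kinds, and $|\chi(p)-c|\le C_0$. Since $w^-_\sigma$ is a cycle, it contains a ray leaving $p$ through a third edge. Let $\zeta$ be the endpoint of that ray. ∎

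**Proposition 4.2.** *If $\chi$ is unbounded on the track of some $\xi\in S_f(A)$, then the book is upright for some $A$-limit of $f$.*

*Proof.* **Step 1: in some $A$-limit, a median section over a nonzero cycle lies near $f(W)$.**

Assume that $\chi$ is unbounded above; the other case is the same. Fix $\eta\ne\xi$ and put $z=z_\xi$. For large $c$, list the median sections of the triples $(\xi,\eta,\zeta)$, with $\zeta\in S_c\setminus\{\xi,\eta\}$, as $m_{c,1},\dots,m_{c,M}$. Repetitions are allowed.

By Lemma 4.1, for each $T\in|z|$ and all sufficiently large $c$, some $i$ satisfies
$$d\big(m_{c,i}(T),f(t^cW)\big)\le C. \tag{3}$$
Fix a nonprincipal ultrafilter on $\mathbb N$. Let $Z_i$ be the set of $T\in|z|$ for which (3) holds for almost every $c$. The sets $Z_1,\dots,Z_M$ cover $|z|$. On any finite subset of $Z_i$, (3) holds for a common $c$.

Let $i$ be least such that $Z_1\cup\dots\cup Z_i$ contains arbitrarily large balls of $|z|$. For some $r$, no $r$-ball of $|z|$ is contained in $Z_1\cup\dots\cup Z_{i-1}$. Hence the $r$-neighbourhood of $Z_i$ contains arbitrarily large balls of $|z|$.

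Median sections are $1$-Lipschitz. So for each $k$ there are $T_k\in|z|$, an integer $c_k$ and a median section $m_k$ that maps $|z|\cap B(T_k,k)$ to within $C+r$ of $f(t^{c_k}W)$. Choose $u_k\in t^{c_k}W$ with $f(u_k)$ within $C+r$ of $m_k(T_k)$.

Translate by $f(u_k)^{-1}$ and pass to a subsequence. The maps $f^{u_k}$ converge. The translated cycles converge to a nonzero cycle. The translated triples converge to a triple of distinct points, since their medians stay bounded.

After renaming, we have an $A$-limit $f$, an $N$-cycle $z\neq 0$ and a median section $m$ such that $m(|z|)$ lies near $f(W)$.

**Step 2: $q|_W$ is a quasi-isometric embedding.**

Choose $g\colon|z|\to W$ with $fg$ at bounded distance from $m$. Then $g$ is a quasi-isometric embedding, and $qg$ is at bounded distance from the inclusion $|z|\subset K$. In particular, $q$ is proper near $g(|z|)$, and $q_\#g_\#z=z\ne0$.

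Thus $g_\#z$ is the fundamental cycle of $W\otimes\mathbb R=\mathbb R^N$. So $g$ is coarsely onto, and $q|_W$ is its coarse inverse.

**Step 3: passing to a minimal set.**

The conclusion of Step 2 passes to $W$-limits. Replace $f$ by an element of a minimal nonempty closed $W$-invariant set of its $W$-limits. By Lemma 2.1 there is a nonzero $N$-cycle $z$ with $|z|\approx q(W)$.

Fix $P=P_{\alpha\beta}$, and write $w_f(P)=\sum_{\xi\in S} z_\xi\otimes\xi$. The flat $P$ is $W$-invariant. By (1) and minimality, every $W$-limit of $f$ has exactly $\#S$ ends on $P$. It follows that there is $r$ such that
$$d\big(f(u),[\xi,\eta]_{q(u)}\big)\le r,\qquad d\big(q(u),|z_\xi|\big)\le r$$
for all $u\in W$ and all distinct $\xi,\eta\in S$. Otherwise two ends would merge, or a coefficient would vanish, in some limit.

Given $u$ and $\xi$, choose $\sigma\in z_\xi$ and $p\in T_\sigma$ with $d(p,f(u))\le r$. All lines in $T_\sigma$ between points of $S$ pass within a fixed distance of $p$. Beyond that distance, every edge of $[p,\xi)$ separates $\xi$ from the rest of $S$, so it belongs to $w_f(P)_\sigma$.

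By (E2), all the rays $[f(u),\xi)$ therefore lie in one bounded neighbourhood of $f(P)$. Hence, for distinct $\xi,\eta\in S$, the cycle $z\otimes(\xi+\eta)$ is supported near $f(P)$. By Lemma 2.1 it equals $w_f(P)$.

So each $S_f(P_{\alpha\beta})$ has two elements, and the coefficient is always $z$. Fix $\gamma\in\partial D$. By (2), any two of the infinitely many pairs $S_f(P_{\alpha\gamma})$ meet in exactly one point. They therefore all share a point. Call it $h\gamma$, and call the other point of $S_f(P_{\alpha\gamma})$ $h\alpha$. By (2), the book is upright. ∎

We also need to retain a prescribed direction while taking limits.

**Lemma 4.3.** *Let $1\neq\theta\in A$, and suppose $q$ is bounded on $\theta^{\mathbb N}=\{\theta^k:k\ge0\}$.*

1. *The set $\theta^{\mathbb N}$ is the track of an end of $A$.*
2. *Suppose also that the functions $\chi$ vanishing on $\theta$ have common kernel $\langle\theta\rangle$. Then some $A$-limit of $f$ satisfies*
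$$\sup_{u\in A,\ k\in\mathbb Z}d\big(q(u),q(u\theta^k)\big)<\infty. \tag{4}$$

*Proof.* By (E1), $f(\theta^{\mathbb N})$ is at bounded distance from a quasi-geodesic ray of $T_0$. Its endpoint $\xi$ is the required end.

For the second statement, fix $\eta\ne\xi$. For $\sigma\in z_\xi$, let $J_\sigma\subset w_\sigma$ be a subray of $[\eta,\xi]_{T_\sigma}$ ending at $\xi$. If $\chi(\theta)=0$, then $\chi$ is bounded on $J_\sigma$. So only finitely many integers $c$, and hence finitely many medians, can arise when Lemma 4.1 is applied to segments of $J_\sigma$.

Shorten $J_\sigma$ to avoid these medians. Each such $\chi$ now varies by at most $2C+1$ on $J_\sigma$. Thus $J_\sigma$ lies uniformly near $f(u_\sigma\langle\theta\rangle)$ for some $u_\sigma\in A$. Since $J_\sigma$ is connected, $f(u_\sigma\theta^k)$ is uniformly near $J_\sigma$ for all large $k$.

Choose $g_k\in F$ with $g_kf(\theta^k)$ bounded. Along a subsequence, the maps $x\mapsto g_kf(\theta^kx)$ converge to a map $f'$, which is an $A$-limit up to left multiplication. We may also assume that $g_k\xi$ and $g_k\eta$ converge to $\xi'\ne\eta'$.

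The elements $g_k$ preserve every fibre. So for each $\sigma\in z_\xi$, the line $[\xi',\eta']_{T_\sigma}$ lies uniformly near $f'(u_\sigma\langle\theta\rangle)$, and $q_{f'}(u_\sigma\langle\theta\rangle)$ lies uniformly near $T_\sigma$.

By Lemma 2.1, $w_{f'}(A)=z_\xi\otimes(\xi'+\eta')$, and the union of the cosets $u_\sigma\langle\theta\rangle$ is coarsely dense in $A$. Since $A$ is abelian, (4) follows. ∎

## 5. At most $2n-2$ books are upright

This section uses the $F$-action on the fibres to turn upright books into fixed subgroups.

**Proposition 5.1.** *Let $\mathcal T$ be a set of Cayley trees of bases of $F$. For $T\in\mathcal T$, let $j_T\colon D\to T$ be $L$-embeddings, all with the same boundary map $h$. Define the subgroup*
$$H=\Big\{g\in F:\ \sup_{T\in\mathcal T}d_T\big(gj_T(1),j_T(1)\big)<\infty\Big\}.$$
*Then, for each $T_*\in\mathcal T$, the set $j_{T_*}(D)$ lies in finitely many $H$-orbits.*

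*Proof.* For $x\in D$, choose $g_x\in F$ with $g_xj_{T_*}(x)=j_{T_*}(1)$, and put $y_x^T=g_xj_T(x)$.

Let $\nu$ be the uniform probability measure on the words of $\partial D$ beginning with $t$, minus the one on words beginning with $t^{-1}$. Put $\mu_x=(g_x\circ h\circ x)_*\nu$. This is a real signed measure on $\partial F$ of total mass zero.

Orient the edges of each $T$ invariantly, and let $\mathcal H_T\cong(\ell^2F)^n$ be the $\ell^2$-space of edges. Let $\mu_x^T(e)$ be the $\mu_x$-mass of the half-tree into which $e$ points.

The outward half-trees of the edges at distance $r$ from $y_x^T$ partition $\partial F$. Under $g_x\circ h\circ x$, the preimage of each lies in a cylinder of $\partial D$ of length at least $r/C-C$, with $C$ uniform. Hence, for uniform constants $C'$, $r_0$ and $\kappa<1$,
$$\max_{d_T(e,y_x^T)=r}|\mu_x^T(e)|\le C'\kappa^r,\qquad \sum_{d_T(e,y_x^T)=r}|\mu_x^T(e)|\le2,$$
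with equality in the second estimate for $r\ge r_0$. So the $\ell^2$-norms on spheres decay exponentially, while $\|\mu_x^T\|$ is uniformly bounded below. There are three consequences.

* **(i)** By (Q2), the equivariant operator $R_x^T\colon\ell^2F\to\mathcal H_T$ with $R_x^T\delta_1=\mu_x^T$ has norm at most a uniform $C_1$.
* **(ii)** The set $\{\mu_x^{T_*}:x\in D\}$ is precompact, because all $y_x^{T_*}$ coincide.
* **(iii)** There are uniform $\varepsilon_0>0$ and $C_2$ such that $\|\mu_x^T-\mu_{x'}^T\|<\varepsilon_0$ implies $d_T(y_x^T,y_{x'}^T)\le C_2$.

We next show that closeness in $\mathcal H_{T_*}$ forces closeness in every $\mathcal H_T$, uniformly in $T$.

Write $R_x=R_x^{T_*}$. As a subset of $\partial F$, each half-tree of $T$ is a finite disjoint union of half-trees of $T_*$. This gives a bounded equivariant operator $J_T\colon\mathcal H_{T_*}\to\mathcal H_T$ with $R_x^T=J_TR_x$. Its norm may depend on $T$.

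Choose $b_x>0$ with $\sum b_x=1$, and put $Q=\sum b_xR_xR_x^*$. By (i), $\|J_TQJ_T^*\|\le C_1^2$. For $\varepsilon>0$, consider the spectral projections
$$\Pi_1=1_{[\varepsilon,\infty)}(Q),\qquad \Pi_2=1_{(0,\varepsilon)}(Q).$$
Since $\Pi_1\le\varepsilon^{-1}Q$, we have $\|J_T\Pi_1\|\le C_1\varepsilon^{-1/2}$. Since $\ker Q=\bigcap\ker R_x^*$, we have $R_x=(\Pi_1+\Pi_2)R_x$. The von Neumann trace $\omega(\varepsilon)$ of $\Pi_2$ tends to $0$ with $\varepsilon$, because $\mathcal H_{T_*}$ has finite von Neumann dimension.

Put $\Delta=R_x-R_{x'}$. Let $\Pi$ be the projection of $\ell^2F$ onto $(\ker\Pi_2\Delta)^\perp$. Then $\|\Pi\delta_1\|^2=\operatorname{tr}\Pi\le\omega(\varepsilon)$. The trace property gives $\|\Delta(1-\Pi)\delta_1\|\le\|\Delta\delta_1\|$. Since
$$J_T\Delta\delta_1=J_T\Pi_1\Delta(1-\Pi)\delta_1+J_T\Delta\Pi\delta_1,$$
we obtain, for every $T$,
$$\|\mu_x^T-\mu_{x'}^T\|\le C_1\varepsilon^{-1/2}\,\|\mu_x^{T_*}-\mu_{x'}^{T_*}\|+2C_1\,\omega(\varepsilon)^{1/2}.$$

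Choose $\varepsilon$ so that the last term is less than $\varepsilon_0/2$. By (ii) and (iii), $D$ has a finite partition such that, for $x,x'$ in the same part,
$$d_T\big(g_xj_T(x),g_{x'}j_T(x')\big)\le C_2\qquad\text{for all }T.$$
The distances from $j_T(x)$ and $j_T(x')$ to $j_T(1)$ are bounded independently of $T$. Hence $g_{x'}^{-1}g_x\in H$. This element sends $j_{T_*}(x)$ to $j_{T_*}(x')$. ∎

**Lemma 5.2.** *Let $\theta_1,\dots,\theta_k$ be distinct automorphisms in one outer class. Suppose they fix a common element $g\neq1$ and each has noncyclic fixed subgroup. Then $k\le2n-2$.*

*Proof.* We may assume that $g$ is not a proper power. Suppose $\theta=\theta_1,\dots,\theta_m$ are similar, and put $V=\mathrm{Fix}\,\theta$. We show that $m\le\operatorname{rk}V$. Since $\operatorname{rk}V\le2(\operatorname{rk}V-1)$, the lemma then follows from (Q1).

We have $\theta_j=\mathrm{ad}_g^{\,t_j}\theta$ for distinct integers $t_j$. Similarity gives $y_j\in F$ with $\theta(y_j)=y_jg^{t_j}$, and we take $y_1=1$. Then $g_j=y_jgy_j^{-1}$ lies in $V$. Consider
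$$G=\langle V,s_2,\dots,s_m\mid s_jgs_j^{-1}=g_j\rangle,\qquad s_1:=1 .$$

We claim that the map $G\to F$ given by $s_j\mapsto y_j$ is injective. Write an element outside $V$ as
$$v_0(s_{a_1}s_{b_1}^{-1})v_1\cdots(s_{a_r}s_{b_r}^{-1})v_r,\qquad v_i\in V,$$
with $r\geq1$ minimal. In particular $a_i\ne b_i$. Apply $\theta^l$ to its image in $F$. The result is a product of the powers $g^{l(t_{a_i}-t_{b_i})}$, separated by the elements $c_i=y_{b_i}^{-1}v_iy_{a_{i+1}}$, with fixed initial and final factors.

Suppose some $c_i$ commutes with $g$. Then $c_i\in\langle g\rangle$, so $\theta(c_i)=c_i$. This forces $b_i=a_{i+1}$ and $v_i\in\langle g_{b_i}\rangle$. The relations of $G$ then shorten the expression, contradicting minimality. So (Q3) applies for large $l$, and the claim follows.

Thus $G$ is free. It has the same Euler characteristic as $V$, hence the same rank. Killing $V$ maps $G$ onto a free group of rank $m-1$ with nontrivial kernel. Finitely generated free groups are Hopfian, so $\operatorname{rk}V\ge m$. ∎

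Now consider an upright book, with data $(z,h)$. For $x\in D$, choose three points of $\partial D$ with median $x$. Let $s_x$ be the median section of their images under $h$.

**Lemma 5.3.** *We have $s_x(|z|)\approx f(xW)$ uniformly. For $T\in q(A)$, the map $x\mapsto s_x(T)$ is a uniform quasi-isometric embedding $D\to T$ with boundary map $h$.*

*Proof.* The three chosen points determine three flats meeting in $xW$. A point of $s_x(|z|)$ lies in the supports of all three cycles, so it is uniformly near $f(xW)$. Conversely, a point of $f(xW)$ is uniformly near all three supports, and (E3) applies.

Since $q(A)\approx|z|$ uniformly, $s_x(T)$ is uniformly near $f(xu_x)$ for some $u_x\in W$. The book is undistorted and $d_T\ge d$, so we get the lower bound on distances.

If $x'$ is adjacent to $x$, then $f(x'u_x)$ is uniformly near both $s_x(T)$ and the section $s_{x'}$. Hence $s_x(T)$ is uniformly near $s_{x'}(T)$, and (E1) gives the upper bound.

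Finally, if $x\in[\alpha,\beta]$, then $s_x(T)$ is uniformly near $[h\alpha,h\beta]_T$. So the boundary map sends $\alpha$ into $\{h\alpha,h\beta\}$ for every $\beta\neq\alpha$. It therefore sends $\alpha$ to $h\alpha$. ∎

**Proposition 5.4.** *For any $L$-embedding $f$, at most $2n-2$ books are upright.*

*Proof.* Let $D_i\times W_i$ be upright for $1\le i\le k$. All these books contain $A$, so they share the data $w_f(A)=z\otimes(\xi+\eta)$. Put $\mathcal T=q(A)$, and let $s^i$ be the section $s_1$ of the $i$th book.

Lemma 5.3 and Proposition 5.1 give subgroups $H_i$. The image of $D_i$ in $T_0$ lies near $H_io$ and has infinitely many limit points, so $H_i$ is noncyclic. The line $[\xi,\eta]_{T_0}$ lies near every $H_io$. By (Q5), there is $1\ne g\in\bigcap H_i$. Choose $y_i\in H_i$ not commuting with $g$.

By Lemma 5.3, each $q|_{W_i}$ is a quasi-isometry onto $\mathcal T$. If $d(s^i(T),s^j(T))\le m$ with $i\neq j$, then $T$ lies in a neighbourhood of $q(W_i\cap W_j)$ whose radius depends on $m$. These neighbourhoods have growth of degree $N-1$, while $\mathcal T$ has growth of degree $N$. So there is $T_m\in\mathcal T$ with
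$$d\big(s^i(T_m),s^j(T_m)\big)>m\qquad\text{for all }i\ne j .$$

Write $s^i(T_m)=\phi_{i,m}o$, with $\phi_{1,m},\dots,\phi_{k,m}$ in one outer class. By the definition of $H_i$, the words $\phi_{i,m}^{-1}(g)$ and $\phi_{i,m}^{-1}(y_i)$ have length bounded independently of $m$. Pass to a subsequence on which they are all constant, and let $m_0$ be its first index.

The automorphisms $\theta_i=\phi_{i,m}\phi_{i,m_0}^{-1}$ lie in one outer class, and $\theta_i$ fixes $g$ and $y_i$. If $\theta_i=\theta_j$, then
$$d\big(s^i(T_m),s^j(T_m)\big)=d\big(s^i(T_{m_0}),s^j(T_{m_0})\big).$$
So the $\theta_i$ are distinct for large $m$, and Lemma 5.2 applies. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *For every $L$-embedding $f$, the flat $A$ has exactly two ends. Their tracks are the two halves of the group $\langle a\rangle$ of inner automorphisms.*

*Proof.* For an end $\xi$, write $i\sim j$ if $v_i-v_j$ is bounded on its track. This is an equivalence relation on $I$. If all letters are equivalent, the track follows one half of $\langle a\rangle$. There are at least two ends, and tracks determine ends. So it suffices to show that all letters are always equivalent.

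Suppose not. Since $n\ge3$, admissible pairs connect $\mathcal L$, so some admissible pair of letters is separated. By Proposition 4.2, its book is upright for some $A$-limit. Among such limits choose one with as many upright books as possible, and call it $f$.

Consider the relation $\sim$ of either end of $A$ for this $f$. An admissible pair is separated exactly when its book is upright. One implication follows from Proposition 4.2 and maximality. For the other, Lemma 5.3 shows that the line joining the two ends passes uniformly near each $f(t^cW)$, tending to the ends as $c\to\pm\infty$.

By Proposition 5.4, at most $2n-2$ admissible pairs are separated. At least one of them consists of letters.

A subset $J\subset I$ of size $s$, with $1\le s\le n-1$, separates
$$s(2n-1-s)-p$$
admissible pairs, where $p\le s$ counts the pairs $\{x,\bar x\}$ it separates. So every nonempty proper subset of $I$ separates at least $2n-3$ admissible pairs. Three or more classes would separate at least $\frac32(2n-3)>2n-2$ of them. Hence there are exactly two classes, $J$ and $I\setminus J$.

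Suppose $p=0$. If both classes have at least two elements, they separate at least $2(2n-3)>2n-2$ pairs. Otherwise one class is $\{0\}$, and no pair of letters is separated. Both cases are impossible.

So $J$ separates some pair $\{y,\bar y\}$. The track follows one half of $\langle\theta_J\rangle$. After replacing $J$ by its complement if necessary, $q$ is bounded on $\theta_J^{\mathbb N}$.

All automorphisms $\theta_J$ for which $J$ separates a letter from its inverse are conjugate in $\Gamma$. To see this, suppose first that $\bar y\in J$ and $y,0\notin J$. Change the basis by multiplying each letter of $J\setminus\{\bar y\}$ on the left by $y$, so that $x$ becomes $yxy^{-1}$ if both $x$ and $\bar x$ lie in $J$. In the new basis, $\theta_J$ is the Nielsen automorphism $y\mapsto ya^{-1}$. If $0\in J$, use $\theta_J=\theta_{I\setminus J}^{-1}$ and the fact that a Nielsen automorphism is conjugate to its inverse.

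In particular, $\theta_J=\psi\theta\psi^{-1}$ for $\theta=\theta_{\{0,y\}}$ and some $\psi\in\Gamma$. Then $q_{f^\psi}$ is bounded on $\theta^{\mathbb N}$. Admissible pairs connect both $\{0,y\}$ and its complement. So Lemma 4.3 gives an $L$-embedding satisfying (4).

Property (4) passes to all $A$-limits. For each of them, $\theta^{\mathbb N}$ is the track of an end, by Lemma 4.3(1). There are $2(2n-3)-1=4n-7$ books with $\chi(\theta)\ne0$. Applying Proposition 4.2 successively makes all of them upright at once. Since $4n-7>2n-2$, this contradicts Proposition 5.4. ∎

*Proof of Theorem B.* Proposition 6.1 applies to every $f^\phi$. So each $w_f(\phi A)$ has two ends and a single coefficient, which we call $z_\phi$.

We claim that $z_{\phi g}=z_\phi$ for all $g\in F$. Since $aA=A$, it suffices to treat $g=y\in\mathcal L$. Replacing $f$ by $f^\phi$, we may assume $\phi=1$.

The book of $\{0,y\}$ has $D=\langle a,b\rangle\le F$, where $b=yay^{-1}$. Each $\theta\in W$ sends $y$ into $y\langle a\rangle$, so $y\theta y^{-1}\in\langle b\rangle\theta$. Hence
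$$\langle a\rangle\times W=A,\qquad \langle b\rangle\times W=yAy^{-1}\approx yA .$$
For $\alpha\in\{a^{\pm\infty},b^{\pm\infty}\}$, let $\xi_\alpha$ be the end of one of these two flats whose track is the ray $[1,\alpha)\subset D$. These four ends are distinct.

Take distinct $\alpha,\beta,\gamma$ among the four points. By (2), an end of $P_{\alpha\beta}$ is also an end of $P_{\alpha\gamma}$ or of $P_{\gamma\beta}$. Its track therefore lies near $[1,\alpha)\times W$ or near $[1,\beta)\times W$. So it is an end of $A$ or of $yA$, and it must be $\xi_\alpha$ or $\xi_\beta$.

Thus $w_f(P_{\alpha\beta})=z_{\alpha\beta}\otimes(\xi_\alpha+\xi_\beta)$. Comparing the coefficients of $\xi_\alpha$ in (2) gives $z_{\alpha\beta}=z_{\alpha\gamma}$. So all these coefficients agree, which proves the claim.

It follows that $q(\phi F)$ lies uniformly near $|z_\phi|$ for every $\phi$.

Let $\Phi$ consist of $1$ and the elements $t'$ of the books of admissible pairs of letters. These automorphisms fix $a$, so the flats $\phi A$, for $\phi\in\Phi$, have the same two ends $\xi,\eta$. In each book $A\cap t'A(t')^{-1}=W$. Therefore
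$$\bigcap_{\phi\in\Phi}\phi A\phi^{-1}=\langle a\rangle .$$

Let $T\in q(F)$. Since $\phi F=F\phi$, the vertex $T$ is uniformly near $|z_\phi|$ for every $\phi\in\Phi$. So $[\xi,\eta]_T$ lies uniformly near each $f(\phi A)$. By (Q5), it lies uniformly near $f(\langle a\rangle)$.

This line follows opposite halves of $f(\langle a\rangle)$ at its two ends, so it passes uniformly near $f(1)$. Hence $T$ is uniformly near $q(1)$, and $q(F)$ is uniformly bounded. Apply this to every $f^\phi$ and use properness of the action of $\mathrm{Out}(F)$ on $K$. ∎

## 7. Recognising splittings and propagating stars

A *cut* is the unordered partition of $\partial F$ defined by an edge of the Cayley tree of some basis. The $F$-orbits of cuts correspond to the nonseparating one-edge free splittings.

For a clopen set $U\subset\partial F$, call $Z\subset\Gamma$ *$U$-bounded* if the sets $\phi^{-1}U$, for $\phi\in Z$, lie in finitely many $F$-orbits. This notion depends only on the $F$-orbit of $U$.

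**Lemma 7.1 (recognition).** *Let $\{U,U^c\}$ be a cut, and let $V$ be a nonempty proper clopen set. If every $U$-bounded set is $V$-bounded, then $\{V,V^c\}$ is an $F$-translate of $\{U,U^c\}$.*

*Proof.* We may assume that $U$ is the set of infinite words beginning with a basis element $x$. Let $F'$ be generated by the other basis elements; it is noncyclic.

Let $G$ be the group of automorphisms that fix $F'$ pointwise and send $x$ to $uxv$, with $u,v\in F'$. It permutes the cosets $gF'$ and preserves their adjacency along $x$-edges. So it permutes the $x$-edges and their cuts. Thus $G$ is $U$-bounded, and therefore $V$-bounded.

*Each set $g\,\partial F'$ lies in $V$ or in $V^c$.* For $1\neq c\in F$, let $\|c\|_V$ be the number of cosets $\langle c\rangle k$ such that $kV$ contains exactly one of $c^{\pm\infty}$. If $V$ is a union of cylinders of length $r$, this condition depends only on the part of the axis of $c$ within distance $r$ of $k$. In particular $\|c\|_V$ is finite. It depends only on the $F$-orbit of $V$, and $\|\phi(c)\|_V=\|c\|_{\phi^{-1}V}$. Hence $\|xu\|_V$ is bounded over $u\in F'$.

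Suppose a translate of $V$ separates $\partial F'$. By density of pairs of axis endpoints, some translate of $V$ separates the endpoints of a cyclically reduced $u\in F'$. A fundamental domain in the axis of $xu^m$ contains $m$ periods of the axis of $u$. So $\|xu^m\|_V\ge m-O(1)$, a contradiction.

Colour each coset $gF'$ according to whether its boundary lies in $V$. Let $X(V)$ be the set of $x$-edges joining different colours. It is finite because $V$ is clopen. It is nonempty because the union of the sets $g\,\partial F'$ is dense. If it is a single edge, the same density proves the lemma.

Suppose $X(V)$ contains two edges. The geodesic beginning with one and ending with the other reads
$$x^{\epsilon_0}c_1x^{\epsilon_1}\cdots c_lx^{\epsilon_l},\qquad c_i\in F',\quad \epsilon_i=\pm1,\quad l\ge1 .$$
Choose $1\ne u\in F'$, not commuting with $c_1$ if $c_1\ne1$. Let $\phi_m\in G$ send $x$ to $u^mxu^m$.

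For the two corresponding edges of $X(\phi_mV)$, each $c_i$ is replaced by $u^{\epsilon_{i-1}m}c_iu^{\epsilon_im}$. For $i=1$ the length of this element tends to infinity; note that $\epsilon_0=\epsilon_1$ if $c_1=1$. So the diameter of $X(\phi_mV)$ is unbounded. This contradicts the $V$-boundedness of $G$. ∎

**Lemma 7.2 (star propagation).** *A homeomorphism $k$ of $\partial F$ that preserves every $F$-orbit of cuts belongs to $F$.*

*Proof.* The map $k$ permutes the half-trees of $T_0$, preserving inclusion and complements. So it is induced by an automorphism of $T_0$, and this automorphism preserves unoriented edge labels. Compose with an element of $F$ so that $k$ fixes $o$.

For a basis element or inverse $x$, let $U_x$ be the set of words beginning with $x$. Then $kU_x=U_{x'}$ with $x'=x^{\pm1}$.

Take another basis element or inverse $y\ne x^{\pm1}$. The set $U_x\cup U_y$ defines a cut: blow up the vertex of the rose by an edge separating the directions $x,y$ from the others, and then collapse the $x$-edge. Hence the partitions defined by $U_x\cup U_y$ and $U_{x'}\cup U_{y'}$ differ by an element of $F$.

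For both partitions, the convex hulls of the two parts meet exactly in $o$. So that element is trivial. The complementary part has $2n-2>2$ directions, so $\{x',y'\}=\{x,y\}$. Hence $x'=x$.

Thus $k$ fixes the star of $o$. The same argument applies at every fixed vertex. Since $T_0$ is connected, $k$ is the identity. ∎

*Proof of Theorem A.* Let $f$ be an $L$-quasi-isometry. Apply Theorem B to $f$ and to a coarse inverse. By (E1), each $f^\phi|_F$ is uniformly close to a uniform quasi-isometry of $F$ fixing $1$. Let $h_\phi$ be its boundary homeomorphism.

By (E2), rays to the same point in different fibres are at finite Hausdorff distance. So there is a single homeomorphism $h$ of $\partial F$ with
$$h_\phi=f(\phi)^{-1}\,h\,\phi\qquad\text{for all }\phi\in\Gamma. \tag{5}$$

Uniform quasi-isometries of $F$ fixing $1$ send a given clopen set to only finitely many clopen sets. Consequently, the maps $h_\phi^{\pm1}$ together send any one $F$-orbit of clopen sets into finitely many $F$-orbits. By (5),
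$$Z\text{ is }U\text{-bounded}\iff f(Z)\text{ is }hU\text{-bounded}.$$

Let $g\in F$ and $k=h^{-1}gh$. If $Z$ is $U$-bounded, then $f(Z)$ is $ghU$-bounded, so $Z$ is $kU$-bounded. By Lemma 7.1, applied to $k$ and $k^{-1}$, the map $k$ preserves every $F$-orbit of cuts. By Lemma 7.2, $k\in F$.

The same argument applies to a coarse inverse of $f$. Hence $h$ normalises $F$, inducing an automorphism $\psi\in\Gamma$. The homeomorphism $\psi^{-1}h$ commutes with $F$, so it fixes all attracting fixed points of elements of $F$. These points are dense, so $h=\psi$.

By (5), $h_\phi=f(\phi)^{-1}\psi\phi$ is now an automorphism of $F$. For a basis element $b$, the element $h_\phi(b)\in F$ acts on $\partial F$ as $h_\phi\, b\, h_\phi^{-1}$. This is the boundary map of a uniform quasi-isometry that moves $1$ a uniformly bounded distance. Applying it to a triple with median $o$ shows that the word $h_\phi(b)$ has uniformly bounded length.

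Thus the elements $f(\phi)^{-1}\psi\phi$ lie in a finite set depending only on $n$ and $L$. In other words, $d(f(\phi),\psi\phi)\le C$.

Finally, $h$ is unchanged by bounded perturbations of $f$, and left multiplication by $\psi$ has $h=\psi$. This proves uniqueness. ∎

*Proof of Corollary C.* Statement 1 is immediate.

A finitely generated group quasi-isometric to $\Gamma$ quasi-acts on $\Gamma$ properly and coboundedly, with uniform constants. Theorem A gives a homomorphism to $\Gamma$ whose left multiplications are uniformly close to this quasi-action. Properness makes the kernel finite, and coboundedness makes the index of the image finite. This proves statement 2.

For statement 3, the map $\mathrm{Aut}(X)\to\mathrm{QI}(X)=\Gamma$ is split by the given action. By Theorem A, its kernel consists exactly of the automorphisms whose displacement is at most a fixed constant. That subgroup is compact because $X$ is locally finite. ∎
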